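\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathbb H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{On the least numbers of ideal and finite vertices\linebreak
of right-angled hyperbolic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Right-angled hyperbolic polytopes of finite volume exist only up to
dimension eight, and from dimension five on they have both ideal and
finite vertices. We determine the least number of vertices of each
kind in all these dimensions. In dimensions $5,6,7,8$ there are at least
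$10,27,126,2160$ ideal vertices and at least $16,72,576,17280$ finite
vertices. Each bound is attained by exactly one polytope, the right-angled
dual of the Gosset polytope. We also prove that the least numbers of facets
in dimensions seven and eight are $56$ and $240$, with the same
equality cases.
\end{abstract}

\section{Introduction}

In dimensions two, three and four, a right-angled hyperbolic polytope
of finite volume may be compact, and it may have all its vertices at
infinity. Both possibilities disappear in dimension five. The compact
case is excluded by Nikulin's inequality; see Potyagailo and
Vinberg~\cite{PV}. The entirely ideal case was excluded by
Kolpakov~\cite{KolpakovDim}, who also showed that the dimension never
exceeds eight. In dimensions five to eight one is thus led to ask how
many vertices of each kind are unavoidable.

Lower bounds for the number of ideal vertices were obtained by
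Nonaka~\cite{Nonaka} and improved by Alexandrov~\cite{Alexandrov} and
Egorov~\cite{Egorov}. Egorov also began the study of the number of finite
vertices. These bounds are far below the known examples. In dimension
eight, for instance, they give $205$ ideal and $41$ finite vertices,
while the smallest known polytope has $2160$ and $17280$.

We solve both extremal problems, with their equality cases, in every
dimension from five to eight. The two kinds of vertices need different
arguments. Ideal vertices are controlled by an identity that bounds
the number of facets in terms of the number of cusps. For finite
vertices we do not bound the size of the polytope in advance. We study
only the facets that contain finite vertices, and show that in an
extremal five-polytope their normals form a rigid configuration.

\subsection{Main results}

Throughout, a \emph{polytope} is a convex, finite-sided hyperbolic
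polytope of finite volume with all dihedral angles equal to $\pi/2$.
We write $f(P)$, $c(P)$ and $a(P)$ for its numbers of facets, ideal
vertices and finite vertices, and $f_k(P)$ for its number of $k$-faces.
Ideal vertices are also called \emph{cusps}.

Let $P^3,\dots,P^8$ be the polytopes of~\cite{PV}; they are dual to the
Gosset polytopes~\cite{ERT}. Every facet of $P^n$ is isometric to
$P^{n-1}$, where $P^2$ is the triangle with angles $\pi/2,0,0$. Their
numbers of facets and vertices are as follows.
\begin{center}
\begin{tabular}{lrrrrrr}
\toprule
$n$&3&4&5&6&7&8\\\midrule
$f(P^n)$&6&10&16&27&56&240\\
$c(P^n)$&3&5&10&27&126&2160\\
$a(P^n)$&2&5&16&72&576&17280\\
\bottomrule
\end{tabular}
\end{center}
An $n$-polytope is \emph{standard} if it is isometric to $P^n$.

\begin{theorem}[Ideal vertices]\label{thm:ideal}
A polytope of dimension $5,6,7,8$ has at least $10,27,126,2160$ ideal
vertices, respectively. Equality holds if and only if it is standard.
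\end{theorem}

\begin{theorem}[Finite vertices]\label{thm:finite}
A polytope of dimension $5,6,7,8$ has at least $16,72,576,17280$ finite
vertices, respectively. Equality holds if and only if it is standard.
\end{theorem}

The proofs require the sharp facet bounds in the two highest
dimensions. We obtain them together with a gap.

\begin{theorem}[Facets in dimensions seven and eight]\label{thm:facets}
A nonstandard seven-polytope has at least $68$ facets, and a nonstandard
eight-polytope has at least $262$. Hence the least numbers of facets in
these dimensions are $56$ and $240$, and only $P^7$ and $P^8$ attain them.
\end{theorem}

\begin{corollary}\label{cor:all}
Let $5\le n\le8$.
\begin{enumerate}
\item A nonstandard $n$-polytope $P$ satisfies $f_k(P)>f_k(P^n)$ for
every $0\le k\le n-1$.
\item Up to isometry, there are only finitely many $n$-polytopes with a
given number of cusps.
\end{enumerate}
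\end{corollary}

\subsection{Outline of the proof}

The argument consists of three steps.
\begin{enumerate}
\item We give each two-face a nonnegative defect. In dimension five
the total defect equals $14c-10f+20$, so that a lower bound for facets
becomes a lower bound for cusps.
\item A nonstandard polytope has a nonstandard facet. Counting the
neighbors of that facet and the facets opposite it at its cusps carries
a gap from each dimension to the next. In dimension eight we must also
count the facets at positive distance from it. This proves
Theorems~\ref{thm:ideal} and~\ref{thm:facets}.
\item In a five-polytope with the fewest finite vertices, every facet
contains either none of them or between five and eight. A parity analysis of
such facets shows that exactly sixteen facets contain finite vertices.
Their Gram matrix has the spectrum of that of $P^5$, and this identifies
the polytope. Double counting then gives Theorem~\ref{thm:finite}.
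\end{enumerate}
No computer calculation is used.

\subsection{Previous work}

The earlier bounds compare with ours as follows.
\begin{center}
\begin{tabular}{llrrrr}
\toprule
&&$n=5$&$n=6$&$n=7$&$n=8$\\\midrule
Ideal vertices&Nonaka~\cite{Nonaka}&1&3&17&36\\
&Alexandrov~\cite{Alexandrov}&2&6&23&135\\
&Egorov~\cite{Egorov}&3&9&35&205\\
&Theorem~\ref{thm:ideal}&10&27&126&2160\\\midrule
Finite vertices&Kolpakov~\cite{KolpakovDim}, Egorov~\cite{Egorov}&1&1&4&41\\
&Theorem~\ref{thm:finite}&16&72&576&17280\\
\bottomrule
\end{tabular}
\end{center}
The facet bounds of Potyagailo--Vinberg~\cite{PV} and
Dufour~\cite{Dufour} are sharp through dimension six, and give $46$ and
$82$ in dimensions seven and eight. The resulting minimality of $P^n$ in
low dimensions, for faces of positive dimension, is treated by Everitt,
Ratcliffe and Tschantz~\cite{ERT}. We claim no novelty for those
cases, but we prove what we need of them along with the gaps.

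The incidence inequalities of Section~\ref{sec:walls} are of the kind
used in~\cite{PV,Dufour}; in particular \eqref{eq:partition} is the
count behind~\cite[Lemma~1]{Dufour}. The double counting of vertices
over facets is used in~\cite{Alexandrov,Egorov}. Alexandrov weights
the ideal vertices of two-faces and applies the Dehn--Sommerville
relations to reprove dimension bounds; Proposition~\ref{prop:defect}
is an identity of this type in dimension five. The idea of combining
reflection doubling with the parity of the number of finite vertices
of a three-face is Egorov's~\cite[Section~4]{Egorov}.
Lemma~\ref{lem:recognition} uses the facet-by-facet propagation that
Kolpakov applies to the $24$-cell in~\cite[Lemma~13.1]{KolpakovSecond}.
Lemma~\ref{lem:exists} is the five-dimensional case
of~\cite[Theorem~2]{KolpakovDim}.

\section{Walls and common neighbors}\label{sec:walls}

Let $P\subset\HH^n\subset\mathbb R^{n,1}$ be a polytope with $n\ge3$.
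Each facet $F$ has an outward unit normal $e_F$, and $P$ is defined by
the inequalities $\ip{x}{e_F}\le0$. Two facets are \emph{adjacent}, or
\emph{neighbors}, if they share a face of codimension two. We use the
following standard facts~\cite{Vinberg,PV}.
\begin{enumerate}
\item[(W1)] Adjacent facets have $\ip{e_F}{e_G}=0$, and distinct
nonadjacent facets have $\ip{e_F}{e_G}\le-1$. We call the latter
\emph{parallel} if equality holds and \emph{divergent} otherwise.
The Gram matrix of the normals determines $P$ up to isometry.
\item[(W2)] The faces of codimension $j$, other than ideal vertices,
correspond bijectively to the sets of $j$ pairwise adjacent facets.
In particular, at most $n$ facets are pairwise adjacent, and $n$ such
facets meet at a finite vertex.
\item[(W3)] Every face of dimension at least two is a polytope. The
facets of a facet $F$ are the faces $F\cap G$ with $G$ adjacent to
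$F$, and their normals are the vectors $e_G$.
\item[(W4)] The link of a cusp is a Euclidean box of dimension $n-1$.
The facets through the cusp form $n-1$ parallel pairs, and facets
from different pairs are adjacent.
\end{enumerate}
Every facet $F$ is nonadjacent to some other facet. Otherwise $P$ would
contain $x\cosh t-e_F\sinh t$ for all $x\in F$ and $t\ge0$, and its
volume would be infinite.

\begin{lemma}[Common neighbors]\label{lem:common}
Two parallel facets share exactly one cusp, and their common neighbors
are the other $2(n-2)$ facets through it. The common neighbors of two
divergent facets are pairwise adjacent, and there are at most $n-1$
of them.
\end{lemma}
\begin{proof}
Let $F,G$ be parallel. The vector $\xi=e_F+e_G$ has square zero and
negative product with every interior point of $P$, so it is a future
null vector. Its product with each facet normal is nonpositive, and
vanishes exactly for $F$, $G$ and their common neighbors. Thus $\xi$ is
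a cusp of $P$, lying on precisely these facets. It spans the only null
line orthogonal to both $e_F$ and $e_G$.

If $F,G$ are divergent, the orthogonal complement of $e_F,e_G$ is
positive definite of dimension $n-1$. It contains the normals of all
common neighbors. No two normals are opposite vectors, so their products
exceed $-1$ and vanish by (W1).
\end{proof}

Write $u(F)$ for the number of facets divergent from $F$. By
Lemma~\ref{lem:common} and (W4), the facets parallel to $F$ correspond
bijectively to the cusps of $F$. Therefore
\begin{equation}\label{eq:partition}
 f(P)=1+f(F)+c(F)+u(F).
\end{equation}
Since $n-1\le2(n-2)$, any two nonadjacent facets satisfy
\begin{equation}\label{eq:two}
 f(P)\ge2+f(F)+f(G)-2(n-2).
\end{equation}
Counting incidences between vertices and facets gives
\begin{equation}\label{eq:incidence}
 \sum_Fc(F)=2(n-1)\,c(P),\qquad \sum_Fa(F)=n\,a(P).
\end{equation}

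The union $D_FP$ of $P$ and its mirror image in $F$ is again a polytope.
The finite vertices on $F$ become interior points of edges, and the
others are duplicated. Hence
\begin{equation}\label{eq:double}
 a(D_FP)=2\bigl(a(P)-a(F)\bigr).
\end{equation}

Finally we record the counts in dimensions two and three. A polygon $Q$
has area $\frac\pi2(a(Q)+2c(Q)-4)>0$, so its \emph{defect}
\[
 d(Q)=a(Q)+2c(Q)-5
\]
is nonnegative. In a three-polytope, finite vertices have valency three
and cusps have valency four. Thus $a$ is even, and Euler's formula gives
\begin{equation}\label{eq:three}
 f=\frac a2+c+2.
\end{equation}
The defects of its faces sum to $3a+8c-5f$. Eliminating $a$, we get
\begin{equation}\label{eq:twelve}
 f+2c\ge12.
\end{equation}

\section{Recognizing the standard polytopes}

\begin{lemma}\label{lem:six}
A three-polytope has at least six faces, with equality only for $P^3$.
\end{lemma}
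\begin{proof}
Every face has at least three sides and is nonadjacent to some other
face. So \eqref{eq:two} gives $f\ge6$, and equality makes every face a
triangle. Then $3a+4c=18$, and \eqref{eq:three} gives $a=2$, $c=3$.
The polytope is a triangular bipyramid with ideal equator. It has six
pairs of nonadjacent faces, and its three cusps account for all of them
as parallel pairs. The Gram matrix is therefore determined.
\end{proof}

\begin{lemma}\label{lem:recognition}
For $4\le n\le8$, an $n$-polytope with only standard facets is standard.
\end{lemma}
\begin{proof}
Let $(E_m)$ be the assertion that every isometry between two facets of
$P^m$, possibly equal, extends to a symmetry of $P^m$. The twelve
combinatorial symmetries of $P^3$ preserve its Gram matrix. They restrict
to twelve distinct isometries from a fixed face onto the six faces.
There are no others, since $P^2$ has two symmetries. This proves $(E_3)$.

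Assume $(E_{n-1})$, and let $P,P'$ be $n$-polytopes with only standard
facets. We show that any isometry from a facet of $P$ onto a facet of
$P'$ extends to an isometry $P\to P'$. This yields both the lemma and
$(E_n)$.

After moving $P$, we may suppose that the given isometry is the identity
of a common facet $F$ with the same outward normal. Let $R$ be a facet
of $F$, and let $G\subset P$ and $G'\subset P'$ be the neighbors of $F$
across $R$. By (W3) they have the same outward normal. They lie in one
hyperplane, on the same side of $R$. By $(E_{n-1})$ the identity of $R$
extends to an isometry $G\to G'$. It fixes the span of $R$ pointwise and
preserves its sides, so it is the identity. Thus $G=G'$. As the
adjacency graphs of the facets are connected, repeating the argument
gives $P=P'$.
\end{proof}

\section{The polygon defect in dimension five}

\begin{proposition}\label{prop:defect}
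For every five-polytope $P$, the sum of the defects of its two-faces is
\[
 \sum_Qd(Q)=14\,c(P)-10\,f(P)+20.
\]
In particular, $7\,c(P)\ge5\,f(P)-10$.
\end{proposition}
\begin{proof}
A finite vertex lies on $5$ edges, $10$ two-faces and $10$ three-faces.
For a cusp, whose link is a four-dimensional box, these numbers are
$16$, $32$ and $24$. Each two-face lies in three three-faces. Counting
the ends of edges, and summing \eqref{eq:three} over the three-faces, we
obtain
\[
 2f_1=5a+16c,\qquad 3f_2=5a+24c+2f_3.
\]
Substitution in Euler's relation $(a+c)-f_1+f_2-f_3+f=2$ gives
\[
 f_2=2a+10c+2f-4.
\]
Consequently $\sum_Qd(Q)=10a+64c-5f_2=14c-10f+20$.
\end{proof}

\section{The gap in the numbers of facets and cusps}\label{sec:gap}

\subsection{Dimension four}

The polytope $P^4$ has $f+c=15$. The induction starts from the
following gap.

\begin{lemma}\label{lem:eighteen}
Every four-polytope has $f\ge10$. A nonstandard four-polytope has
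$f+c\ge18$.
\end{lemma}
\begin{proof}
Write $f=f(P)$ and $c=c(P)$. By \eqref{eq:two}, nonadjacent facets
satisfy $f(F)+f(G)\le f+2$. Lemma~\ref{lem:six} then gives
$6\le f(F)\le f-4$ for every facet. Hence $f\ge10$. If $f=10$, all
facets are standard, and so is $P$.

Suppose $f=11$. A facet with six faces has three cusps. A facet with
seven faces has at least three by \eqref{eq:twelve} and at most three by
\eqref{eq:partition}. Thus \eqref{eq:incidence} reads $6c=33$, which is
impossible.

It remains to treat $12\le f\le17$. The facets with $f(F)>f/2+1$ are
pairwise adjacent, so there are at most four of them. We apply
\eqref{eq:twelve} and \eqref{eq:incidence}.
\begin{enumerate}
\item If $f=12$, at least eight facets have $f(F)\le7$ and hence
$c(F)\ge3$. The others have $f(F)\le8$ and $c(F)\ge2$. So $6c\ge32$ and
$c\ge6$.
\item If $f=13$, at least nine facets have $f(F)\le7$. So $6c\ge27$ and
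$c\ge5$.
\item If $14\le f\le17$, at least ten facets have $f(F)\le9$ and hence
$c(F)\ge2$. So $6c\ge20$ and $c\ge4$.
\end{enumerate}
In each case $f+c\ge18$.
\end{proof}

\subsection{Dimensions five, six and seven}

\begin{proposition}\label{prop:gap}
A nonstandard polytope of dimension $5,6,7$ has at least $19,33,68$
facets and at least $13,34,154$ cusps, respectively.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:recognition} there is a nonstandard facet. We apply
\eqref{eq:partition} to it.

In dimension five, Lemma~\ref{lem:eighteen} gives $f\ge19$.
Proposition~\ref{prop:defect} gives $7c\ge85$, so $c\ge13$.

In dimension six it follows that $f\ge1+19+13=33$. Every facet has at
least ten cusps, and the nonstandard one has more. Thus
\eqref{eq:incidence} gives $10c>10f$, so $c\ge34$.

In dimension seven we get $f\ge1+33+34=68$. In the same way
$12c>27f\ge1836$, so $c\ge154$.
\end{proof}

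\subsection{Divergent facets in dimension eight}

One more step of this induction would give only $1+68+154=223$ facets.
We need the term $u(F)$ in \eqref{eq:partition}.

\begin{lemma}\label{lem:divergent}
Let $F$ be a facet of an eight-polytope. Then $u(F)$ is at least the
number of standard facets of $F$.
\end{lemma}
\begin{proof}
A facet $H$ divergent from $F$ has at most seven neighbors in common with
$F$. If it has any, let it divide a unit of weight equally among them.
The total weight is at most $u(F)$. It suffices to show that a neighbor
$G$ of $F$ receives at least one unit whenever $F\cap G$ is standard.

Apply \eqref{eq:partition} to the facet $F\cap G$ of $G$. Since
$f(P^6)=c(P^6)=27$, exactly $f(G)-55$ neighbors of $G$ are divergent from
$F$. If $G$ is nonstandard, there are at least thirteen of them by
Proposition~\ref{prop:gap}, and $G$ receives at least $13/7$.

If $G$ is standard, there is exactly one such neighbor $H$. Suppose that
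$F$ and $H$ had a second common neighbor $G'$. By Lemma~\ref{lem:common}
it would be adjacent to $G$. Then $G\cap G'$ would be a copy of $P^6$ in
which $F$ and $H$ cut out divergent facets. But $P^6$ has no divergent
facets, by \eqref{eq:partition} and $27=1+16+10$. So $G$ receives the
whole unit of $H$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ideal} and~\ref{thm:facets}]
Proposition~\ref{prop:gap} covers dimensions five to seven. Let $P$ be a
nonstandard eight-polytope and $F$ a nonstandard facet. For a facet $R$
of $F$, put $\varepsilon(R)=1$ if $R$ is standard and $\varepsilon(R)=0$
otherwise. By \eqref{eq:partition}, \eqref{eq:incidence} and
Lemma~\ref{lem:divergent},
\[
 f(P)\ge1+\sum_R\Bigl(1+\frac{c(R)}{12}+\varepsilon(R)\Bigr).
\]
A standard $R$ contributes $51/12$, and a nonstandard one at least
$46/12$. There are at least $68$ terms, so
$f(P)\ge1+68\cdot46/12>261$. Finally every facet of $P$ has at least
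$126$ cusps, whence $c(P)\ge9f(P)>2160$.
\end{proof}

\section{Four-polytopes with few finite vertices}\label{sec:four}

Call a facet \emph{marked} if it contains a finite vertex, and let $m(P)$
be the number of marked facets. The \emph{trace} of a facet is its set of
finite vertices. Facets with intersecting traces are adjacent. In a
four-polytope every trace has even cardinality, and three facets have at
most two finite vertices in common.

\begin{lemma}\label{lem:five}
A four-polytope with a finite vertex has at least five finite vertices.
\end{lemma}
\begin{proof}
Each of the four facets at a finite vertex contains another finite
vertex, and no other vertex lies on all four. Thus $a\ge3$. If $a=3$,
a marked facet has a trace of size two. Doubling across it gives a
polytope with $a=2$, which we have just excluded.

Suppose that the finite vertices are $1,2,3,4$. A nonempty trace is a
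pair or the whole set. Let $n_{ij}$ count the facets with trace
$\{i,j\}$. Every vertex lies on four facets, so $\sum_{j\ne i}n_{ij}$ does
not depend on $i$. It follows that
\[
 n_{12}=n_{34},\qquad n_{13}=n_{24},\qquad n_{14}=n_{23}.
\]
At least two of these three numbers are positive, since otherwise two
vertices would lie on the same four facets.

Assume that all three are positive. Consider the facets whose trace is
$\{1,2\}$, $\{1,3\}$, $\{2,3\}$ or the whole set. They are pairwise
adjacent, and there are four of them because $n_{23}=n_{14}$. By (W2)
they meet at a finite vertex. But their traces have empty intersection.

We may therefore assume that $n_{13}=0$ and $n_{12},n_{14}>0$. A facet $A$
with trace $\{1,2\}$ cannot be adjacent to all four facets at the vertex
$3$. So it is nonadjacent to a facet $C$, whose trace must be $\{3,4\}$.
Likewise there are nonadjacent facets $B,D$ with traces $\{2,3\}$ and
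$\{1,4\}$. Both are common neighbors of $A$ and $C$. By
Lemma~\ref{lem:common}, $A,C$ and $B,D$ are two parallel pairs at one
cusp. Each facet at the vertex $1$ is a common neighbor of one of these
pairs, and so passes through this cusp. This is impossible, because the
four facets meet only at the vertex $1$.
\end{proof}

\begin{lemma}\label{lem:types}
A four-polytope with $5\le a\le8$ is of one of the following types:
\begin{enumerate}
\item[(i)] $a\le7$ and $m\ge10$;
\item[(ii)] $a=8$ and $m\ge8$;
\item[(iii)] $a=6$, and the finite vertices are those of a compact
hexagonal two-face.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a facet \emph{full} if it contains all the finite vertices. There
are at most two full facets, and none if $a$ is odd. By \eqref{eq:double}
and Lemma~\ref{lem:five}, every other trace has size at most $a-3$. The
sizes of all traces sum to $4a$.

Suppose that two facets are full. They meet in a polygon $Q$ containing
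all the finite vertices. Any other marked facet meets $Q$ in a side. By
parity its trace consists of both ends of that side. Thus a side of $Q$
with one finite end has two, and $Q$ is a compact $a$-gon. Moreover
$m=a+2$. This is type (iii) if $a=6$, and type (ii) if $a=8$.

Now suppose that at most one facet is full.
\begin{enumerate}
\item If $a=5$, all nonempty traces are pairs, and $m=10$.
\item If $a=6$, all nonempty proper traces are pairs. So $m=10$ if there
is a full facet, and $m=12$ otherwise.
\item If $a=7$, the nonempty traces have size two or four. Those of size
four intersect pairwise, so they belong to $q\le4$ facets. Then
$m=14-q\ge10$.
\item If $a=8$, proper traces have size at most four. The inequality
$m\le7$ would force one full facet and six facets with traces of size
four. These six traces are distinct, since otherwise three facets,
including the full one, would share four finite vertices. Two of the
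seven facets are nonadjacent by (W2), and their traces are
complementary. The other five traces meet both of them. This gives five
common neighbors, whereas Lemma~\ref{lem:common} allows four. So $m\ge8$.
\qedhere
\end{enumerate}
\end{proof}

\section{Sixteen finite vertices in dimension five}\label{sec:sixteen}

The starting point is the following theorem of Kolpakov. We include a
short proof based on his farthest-facet projection~\cite{KolpakovDim}.

\begin{lemma}\label{lem:exists}
Every five-polytope has a finite vertex.
\end{lemma}
\begin{proof}
Let $x$ be an interior point. The \emph{height} of a facet $G$ is
$-\ip{x}{e_G}$, the hyperbolic sine of the distance from $x$ to its
hyperplane. Choose a facet $F$ of greatest height $t$. By (W1) the point
$x'=(x+te_F)/\sqrt{1+t^2}$ is interior to $F$. By (W3) the heights of the
facets of $F$ from $x'$ are at most $t/\sqrt{1+t^2}$. So the inverse
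square of the greatest height increases by at least one.

After three steps we reach an interior point of a polygon from which
all heights are less than $1/\sqrt3$. A complete geodesic at height $t$
subtends an angle $2\theta$ with $\cos\theta=t/\sqrt{1+t^2}$. For
$t<1/\sqrt3$ this angle exceeds $2\pi/3$. The polygon therefore cannot
have three sides with both ends ideal.
\end{proof}

\begin{proposition}\label{prop:sixteen}
Every five-polytope has at least sixteen finite vertices, with equality
only for $P^5$.
\end{proposition}

For the rest of the section let $P$ be any five-polytope with the least
possible number of finite vertices. We must show that $P$ is standard.
By Lemma~\ref{lem:exists} and the example of $P^5$, we have
$1\le a(P)\le16$. Minimality and \eqref{eq:double} give $a(F)\le a(P)/2$
for every facet. By Lemma~\ref{lem:five}, every marked facet has
$5\le a(F)\le8$, and so is of one of the types of
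Lemma~\ref{lem:types}. Moreover
\begin{equation}\label{eq:budget}
 5\,m(P)\le\sum_Fa(F)=5\,a(P)\le80.
\end{equation}

\subsection{Exactly sixteen marked facets}

A marked facet $F$ has at least $m(F)$ marked neighbors, one across each
of its own marked facets. Two nonadjacent facets have at most six common
neighbors. Hence, for nonadjacent marked facets $F,G$,
\begin{equation}\label{eq:marked}
 m(P)\ge2+m(F)+m(G)-6.
\end{equation}

\begin{lemma}\label{lem:pair}
There are two nonadjacent marked facets of type \textup{(i)}.
\end{lemma}
\begin{proof}
Suppose first that some facet is of type (iii), with compact hexagon $Q$.
Three alternate sides of $Q$ are cut out by three facets of $P$. These
facets are marked, and they are pairwise nonadjacent by (W3). Their
traces are disjoint, and each has at least five elements. Since
$a(P)\le16$, two of them have exactly five. The corresponding facets are
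of type (i).

Now suppose that no facet is of type (iii) and that the lemma fails.
The facets of type (i) are then pairwise adjacent, so there are at most
five. All other marked facets have eight finite vertices. Every marked
facet has $m(F)\ge8$. Thus $m(P)\ge9$, and some two marked facets are
nonadjacent. Inequality \eqref{eq:marked} improves this to $m(P)\ge12$.
Therefore
\[
 \sum_Fa(F)\ge5\cdot5+7\cdot8=81,
\]
contrary to \eqref{eq:budget}.
\end{proof}

For the pair of Lemma~\ref{lem:pair}, inequality \eqref{eq:marked} gives
$m(P)\ge16$. Equality must hold throughout \eqref{eq:budget}. So
$a(P)=m(P)=16$, and every marked facet has five finite vertices and is of
type (i).

Equality then holds in \eqref{eq:marked} for \emph{every} nonadjacent
marked pair. Each member of such a pair has exactly ten marked
neighbors, and the pair has six common neighbors, all marked. By
Lemma~\ref{lem:common} the pair is parallel.

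Every marked facet belongs to such a pair. Indeed, a marked facet
adjacent to all the others would be one of the six common neighbors of
the pair in Lemma~\ref{lem:pair}. By (W4) it would be parallel to another
of the six, which is also marked. We conclude that each marked facet is
adjacent to ten marked facets and parallel to the remaining five.

\subsection{From sixteen normals to the polytope}

The Gram matrix of the marked normals is $I-A$, where $A$ is the
adjacency matrix of the five-regular graph of parallel pairs. As a Gram
matrix of vectors in $\mathbb R^{5,1}$, it has at most one negative
eigenvalue and at most five positive ones. The constant vector has
eigenvalue $-4$. So the other eigenvalues are ten zeros and five numbers
$\lambda_1,\dots,\lambda_5\ge0$. The traces of $I-A$ and $(I-A)^2$ are
$16$ and $96$. Thus
\[
 \sum_i\lambda_i=20,\qquad \sum_i\lambda_i^2=80,\qquad
 \sum_i(\lambda_i-4)^2=0.
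\]
On the orthogonal complement of the constant vector, $A$ therefore has
only the eigenvalues $1$ and $-3$. If $J$ is the matrix of ones, this
means that
\[
 A^2+2A-3I=2J.
\]
So the graph has no triangles, and any two nodes not joined by an edge
are joined to exactly two common nodes.

These conditions characterize the Clebsch graph. To see this, fix a
node. The five nodes joined to it are mutually unjoined, and the other
ten correspond bijectively to the pairs among these five. Each of the ten
is joined to three others of the ten. As there are no triangles, these
must correspond to the three disjoint pairs.

We now know that the minimum of $a$ is sixteen, so the whole argument
applies to $P^5$ as well. All sixteen facets of $P^5$ are marked. Thus
the normals of $P^5$ and the marked normals of $P$ have the same Gram
matrix, of rank six. A Lorentz transformation carries one system to the
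other. It preserves the time orientation: in both systems the sum of the
normals has square $-64$ and negative product with interior points.
After an isometry we may assume that the two systems coincide. Then
$P\subset P^5$.

A finite vertex of $P^5$ is the intersection of five mutually orthogonal
walls. The corresponding facets of $P$ are pairwise adjacent, so by (W2)
it is a vertex of $P$. A cusp of $P^5$ is represented by the sum of the
normals of a parallel pair, so by Lemma~\ref{lem:common} it is a cusp of
$P$. Since $P^5$ is the convex hull of its vertices, $P=P^5$. This
proves Proposition~\ref{prop:sixteen}.

\section{Higher dimensions and equality}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Proposition~\ref{prop:sixteen} is the case $n=5$. Let $6\le n\le8$, and
let $P$ be a nonstandard $n$-polytope. By Section~\ref{sec:gap} it has
more facets than $P^n$. Induction and \eqref{eq:incidence} give
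\[
 n\,a(P)\ge f(P)\,a(P^{n-1})>f(P^n)\,a(P^{n-1})=n\,a(P^n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The case $k=0$ of the first assertion follows from
Theorems~\ref{thm:ideal} and~\ref{thm:finite}. For $1\le k\le n-2$, (W2)
gives
\[
 (n-k)f_k(P)=\sum_Ff_k(F).
\]
We have shown that $f(P)\ge f(P^n)$ in every dimension from two to eight.
Induction on $n$ gives $f_k(P)\ge f_k(P^n)$ for $1\le k\le n-1$, and the
inequality is strict whenever $f(P)>f(P^n)$. This is the case for
nonstandard $P$.

For the second assertion, Proposition~\ref{prop:defect} gives
$f\le(7c+10)/5$ in dimension five. In dimensions six, seven and eight,
Theorem~\ref{thm:ideal} and \eqref{eq:incidence} give $f\le c$,
$f\le4c/9$ and $f\le c/9$. So a given number of cusps allows only finitely
many adjacency graphs of facets. The graph determines the reflection
group with its Coxeter generators. By Mostow--Prasad rigidity it
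determines the numbers $|\ip{e_F}{e_G}|$, and hence the polytope by (W1).
\end{proof}

\end{document}
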